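# Eventual regularity from the energy inequality, with a sharp condition on the dissipation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kiselev proved that vanishing viscosity solutions of the supercritical Burgers, SQG and modified SQG equations become smooth after a finite time. We prove this for every Leray–Hopf solution, including SQG solutions with data in $\dot H^{-1/2}$, and for generalized SQG in the whole supercritical range, including singular velocities. On the torus the dissipation symbol $m$ need only satisfy $\int^\infty dr/(r\,m(r))<\infty$. This condition is sharp: when it fails, the Burgers equation has smooth data that form a shock lasting forever. The regularity proof uses no maximum principle. It also applies to the Navier–Stokes equations in every dimension with arbitrarily weak fractional dissipation, and to three-dimensional Hall–MHD.

## 1. Introduction

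Consider the active scalar equation
$$\partial_t\theta=v\cdot\nabla\theta-L\theta \tag{1.1}$$
on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ or $\mathbb R^d$. The Burgers equation has $d=1$ and $v=\theta$. The generalized SQG equation has $d=2$ and $v=\nabla^\perp(-\Delta)^{-\gamma}\theta$ with $0<\gamma<1$; SQG is $\gamma=1/2$. For $L=(-\Delta)^\alpha$, the supercritical ranges are $\alpha<1/2$ and $\alpha+\gamma<1$, respectively.

### Previous results

Eventual regularity was first proved for $\alpha$ close to $1/2$, by Silvestre [23] for SQG and by Chan, Czubak and Silvestre [3] for Burgers. Dabkowski [8] treated SQG for all $\alpha>0$. Kiselev [14] treated Burgers, and generalized SQG with $1/2\le\gamma<1$, for all supercritical $\alpha>0$. The strongest later results that I know are the following.

* Coti Zelati and Vicol [7] gave an explicit regularization time for SQG, which tends to zero as $\alpha\uparrow1/2$.
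* For singular velocities, $\gamma<1/2$, Miao and Xue [20] treated $\alpha>1-2\gamma$. They noted that their estimates for the viscous approximations hold for $\alpha+\gamma>1/2$. Lazar and Xue [16] constructed eventually smooth solutions from $L^1\cap L^2$ data for $1/2<\alpha+\gamma<1$, $\alpha\le 1/2$, and for related velocity laws.
* Miao and Xue [21] allowed Lévy diffusions of stable type.

These proofs rest on maximum principles or level set inequalities. They concern solutions obtained by approximations that respect this structure, or solutions assumed to have it. They proceed through a Hölder estimate above the critical exponent $2-2\gamma-2\alpha$, and they leave out the range $\alpha+\gamma\le1/2$, where that exponent is at least $1$.

For systems, the classical argument of Leray [17] needs the energy dissipation to control a critical norm. It covers Navier–Stokes in dimensions $d\le4$ (see Kato [13]) and the three-dimensional fractional equations with $\alpha\ge5/6$ (Jiu and Wang [11]). Colombo and Haffter [6] remark that the SQG argument, which works for any $\alpha>0$, does not appear to apply to Navier–Stokes. Jung and Shin [12] record eventual smoothness for three-dimensional Hall–MHD as unknown.

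### New results

Throughout, $m:(0,\infty)\to(0,\infty)$ is continuous and nondecreasing. In (1.1), $L$ is a Fourier multiplier that preserves real functions, with symbol $\ell$ satisfying
$$\operatorname{Re}\ell(\xi)\ge m(|\xi|),\qquad |\ell(\xi)|\le C(1+|\xi|)^C .$$
We assume neither smoothness of $\ell$ nor positivity of a kernel. The key condition is
$$\int_1^\infty\frac{dr}{r\,m(r)}<\infty. \tag{O}$$

We treat four cases, each with an energy space $X$ and an exponent $\beta$.

| Case | Velocity | $X$ | $\beta$ |
|---|---|---|---|
| (a) | Burgers | $L^2$ | $1$ |
| (b) | generalized SQG, $0<\gamma<1$ | $L^2$ | $2-2\gamma$ |
| (c) | generalized SQG, $0<\gamma<1$ | $\dot H^{-\gamma}$ | $2-\gamma$ |
| (d) | any divergence-free Fourier multiplier with bounded symbol, $d\ge 2$ | $L^2$ | $1$ |

A *Leray–Hopf solution* is a weak solution, weakly continuous in $X$, that satisfies the strong energy inequality
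$$\|\theta(t)\|_X^2+2\int_{t_0}^t\langle L\theta,\theta\rangle_X\,dt'\le\|\theta(t_0)\|_X^2\qquad\text{for all }t\ge t_0,$$
for $t_0=0$ and for almost every $t_0>0$. Section 2 gives the precise definition. On the torus we take mean zero. This loses nothing: the mean is conserved, and subtracting it at most adds a skew-adjoint term to $L$.

**Theorem 1.** *Consider any of the cases (a)–(d).*

1. *On $\mathbb T^d$, assume (O). Then every Leray–Hopf solution is $C^\infty$ for $t>T$, where $T\le C\log(2+\|\theta_0\|_X)$.*
2. *On $\mathbb T^d$ or $\mathbb R^d$, let $m(r)=r^{2\alpha}$ with $0<2\alpha<\beta+d/2$. Then every Leray–Hopf solution is $C^\infty$ for $t>T$, where*
$$T=C\,\|\theta_0\|_X^{\,2\alpha/(\beta+d/2-2\alpha)}.$$

*In both parts, every $H^\sigma$ norm is bounded uniformly on $[T+\tau,\infty)$ for each $\tau>0$. The time $T$ and these bounds depend on $L$ only through $m$, and on the solution only through $\|\theta_0\|_X$.*

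Taking $L=(-\Delta)^\alpha-\epsilon\Delta$ with $\epsilon\ge0$ recovers the eventual regularity statements of [14, Theorems 1.1–1.4], uniformly in $\epsilon$. Theorem 1 goes beyond the results above in three ways:

* It covers all Leray–Hopf solutions, even in Marchand's class $\dot H^{-1/2}$ [19].
* It covers the missing range $\alpha+\gamma\le1/2$.
* It allows dissipation weaker than every power, such as $\log^{p}(2+|D|)$ with $p>1$.

The next theorem shows that (O) is the exact threshold for Burgers. Let $K\ge0$ be nonincreasing on $(0,\pi]$ and not identically zero. Assume the supercriticality condition $\int_0^\pi y^\kappa K(y)\,dy<\infty$ for some $\kappa\in(0,1)$. On $\mathbb T$, put
$$L\theta(x)=\int_{-\pi}^{\pi}\big(\theta(x)-\theta(x+y)\big)K(|y|)\,dy. \tag{1.2}$$
This class contains $(-\Delta)^\alpha$ for $0<\alpha<1/2$.

**Theorem 2.** *Consider the Burgers equation on $\mathbb T$, with $L$ given by (1.2) and symbol $\ell$.*

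1. *If $\sum_{k\ge1}\frac1{k\ell(k)}<\infty$, every Leray–Hopf solution is eventually smooth.*
2. *If $\sum_{k\ge1}\frac1{k\ell(k)}=\infty$, let $\theta_0=a_0\sin x$ with $a_0$ sufficiently large. There are $t_1<\infty$ and a positive function $a(t)$ such that every vanishing viscosity solution satisfies, for all $t\ge t_1$,*
$$\theta(x,t)=-\theta(-x,t)\ge a(t)\cos(x/2)\qquad\text{for a.e. }x\in(0,\pi).$$
*In particular, this Leray–Hopf solution is discontinuous at every time $t\ge t_1$.*

For example, $K(y)=y^{-1}(\log\log(100/y))^q$ with $q\ge0$ gives $\ell(k)\asymp\log k\,(\log\log k)^q$ for large $k$. Eventual regularity then holds exactly when $q>1$. For $0<q\le1$ the linear semigroup is instantly smoothing, yet the shock never disappears. This threshold is different from the threshold for shock *formation* found in [9], which lies near $\ell(k)=|k|$.

**Theorem 3.** *Leray–Hopf solutions, understood with the strong energy inequality, are $C^\infty$ after a finite time for each of the following unforced systems.*

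1. *Navier–Stokes with dissipation $(-\Delta)^\alpha$ on $\mathbb T^d$ or $\mathbb R^d$, for any $d\ge2$ and $0<\alpha<(d+2)/4$. The time is at most $C\|u_0\|_{L^2}^{4\alpha/(d+2-4\alpha)}$.*
2. *Viscous, resistive Hall–MHD on $\mathbb T^3$ or $\mathbb R^3$. The time is bounded in terms of the initial energy.*

These theorems do not exclude singularities before $T$. Our constants also do not recover the limit $T\to0$ as $\alpha\uparrow1/2$ proved in [7].

### Method

We estimate an $H^s$ norm whose weight is frozen above a frequency $N(t)$. Its square is a multiple of the energy minus a quantity involving only bounded frequencies, so it can be estimated for any Leray–Hopf solution. Dissipation pays for moving the cutoff at speed $\dot N\sim N\,m(N)$. Condition (O) says that the cutoff reaches infinity in finite time.

The picture of regularity spreading from large to small scales is Kiselev's. For $m=r^{2\alpha}$, the length $1/N$ obeys his equation $\dot\xi_0=-C\xi_0^{1-2\alpha}$. The truncated weight resembles the multiplier of the I-method [5]. Time-dependent Fourier cutoffs and weights go back to Schonbek [22] and Foias–Temam [10]. Low-frequency energy identities for weak solutions are standard in the study of energy flux [4].

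## 2. A general theorem

Let $\Gamma=\mathbb Z^d\setminus\{0\}$ with counting measure, or $\Gamma=\mathbb R^d\setminus\{0\}$ with Lebesgue measure. The Fourier transform is unitary, $\|\cdot\|$ is the $L^2$ norm, and $P_R$ is the projection onto frequencies $|\xi|\le R$. For $u$ with values in $\mathbb R^n$, consider
$$\partial_tu+Lu=Q(u). \tag{2.1}$$

**The linear part.** The symbol $\ell(\xi)$ is a measurable matrix function, bounded by a polynomial, with $\ell(-\xi)=\overline{\ell(\xi)}$ and
$$\operatorname{Re}\big(\ell(\xi)z\cdot\bar z\big)\ge m(|\xi|)|z|^2\qquad(z\in\mathbb C^n).$$

**The nonlinearity.** Let $\Sigma=\{(\xi_1,\xi_2,\xi_3)\in\Gamma^3:\xi_1+\xi_2+\xi_3=0\}$, with the permutation invariant measure $d\xi_1d\xi_2$. We assume that $Q$ preserves real functions and that
$$\langle Q(u),\varphi\rangle=\int_\Sigma b(\xi_1,\xi_2,\xi_3)\big[\hat\varphi(\xi_1),\hat u(\xi_2),\hat u(\xi_3)\big],$$
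where $b$ is a measurable family of trilinear forms on $\mathbb C^n$. Write $b_{ijk}=b(\xi_i,\xi_j,\xi_k)[z_i,z_j,z_k]$ and $r_i=|\xi_i|$. Let $r_{\min}$ and $r_{\rm med}$ be the smallest and the middle of the three numbers $r_i$. Our hypotheses are
$$b_{123}=b_{132},\qquad b_{123}+b_{231}+b_{312}=0, \tag{Q1}$$
$$|b_{123}|\le A\,r_1\,r_{\min}^{\beta-1}\,h(r_{\rm med})\,|z_1||z_2||z_3|. \tag{Q2}$$
Here $\beta>1-d/2$, the function $h$ is positive and nondecreasing, and $h/m$ is nonincreasing and tends to $0$ at infinity. In particular, $h\le C(1+m)$.

The second identity in (Q1) is the polarized form of $\langle Q(u),u\rangle=0$. We use $h\equiv1$ in every application except Hall–MHD. This choice is allowed under (O), since (O) forces $m\to\infty$.

We will repeatedly use Young's inequality
$$\int_\Sigma|f_1(\xi_1)f_2(\xi_2)f_3(\xi_3)|\le\|f_1\|_{L^1}\|f_2\|\|f_3\|. \tag{2.2}$$

If $r_1\le R$, then $h(r_{\rm med})\le h(R)+\sqrt{h(r_2)h(r_3)}$. Also $r_{\min}^{\beta-1}\le\sum_ik(\xi_i)$, where $k=|\xi|^{\beta-1}1_{|\xi|\le R}\in L^2(\Gamma)$. Apply (2.2), putting the factor that carries $k$ in $L^1$. This shows that the integral defining $\langle Q(u),P_R\varphi\rangle$ converges absolutely when $(1+h)^{1/2}\hat u\in L^2$, and that
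$$\|P_RQ(u)\|\le C_R\|(1+h)^{1/2}\hat u\|^2. \tag{2.3}$$

Put $e(t,\xi)=\operatorname{Re}(\ell\hat u\cdot\overline{\hat u})\ge m|\hat u|^2$ and $\mathcal D(t)=\int_\Gamma e(t,\xi)\,d\xi$.

**Definition.** A *Leray–Hopf solution* of (2.1) is a weakly continuous map $u:[0,\infty)\to L^2$, with $u(0)=u_0$, that has two properties.

* For $t_0=0$ and almost every $t_0>0$,
$$\|u(t)\|^2+2\int_{t_0}^t\mathcal D\le\|u(t_0)\|^2\qquad\text{for all }t\ge t_0. \tag{E}$$
We call such $t_0$ *good*.
* For all $R$ and $t$, we have $P_Ru(t)=P_Ru_0+\int_0^tP_R\big(Q(u)-Lu\big)\,dt'$.

The last integral converges in $L^2$, by (2.3) and (E). The second property is the usual weak formulation, written for band-limited test functions.

Fix $s>\beta+d/2$; note that $s>1$. For $\lambda>0$ define
$$c_s=2^{s+2}(1+2s),\qquad W_\lambda(\xi)=\max\Big(1,\frac{|\xi|}\lambda\Big)^s,$$
$$g(\xi)=\frac{|\xi|^\beta h(|\xi|)}{m(|\xi|)},\qquad\Theta(\lambda)=\|g/W_\lambda\|_{L^2(\Gamma)}.$$
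Assume that $g$ is square integrable on $\Gamma\cap\{|\xi|\le1\}$, which is automatic on the torus. Since $g\le C|\xi|^\beta$ for $|\xi|\ge1$, the number $\Theta(\lambda)$ is finite. By dominated convergence, $\Theta(\lambda)\to0$ as $\lambda\to0$.

**Theorem 4.** *Assume the hypotheses of this section and (O). Given $u_0\in L^2$, choose $\lambda>0$ with*
$$c_sA\,\Theta(\lambda)\|u_0\|<1, \tag{2.4}$$
*and set*
$$T=2s\int_\lambda^\infty\frac{dr}{r\,m(r)}.$$
*Then every Leray–Hopf solution with datum $u_0$ satisfies*
$$\|W_\lambda\hat u(t)\|\le\|u_0\|\qquad(t\ge T). \tag{2.5}$$
*For every $\sigma\ge s$ and $\tau>0$,*
$$\sup_{t\ge T+\tau}\|u(t)\|_{H^\sigma}\le C\|u_0\|, \tag{2.6}$$
*where $C$ depends only on $\sigma,\tau,s,\lambda,\beta,m,h,\Gamma$. The solution is $C^\infty$ in space and time for $t>T$.*

**Remark 5 (approximations).** The hypotheses and constants are unchanged if we add $-\epsilon\Delta$ to $L$, or multiply $b$ by the Galerkin cutoff $1_{\max r_i\le R}$. So (2.5) and (2.6) hold uniformly for these approximations, when their data have norm at most $\|u_0\|$. The bounds pass to weak limits, even on $\mathbb R^d$ and even if (E) is not known for the limit.

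On the torus with $h=1$ and $m\to\infty$, the usual compactness argument shows that such limits are Leray–Hopf solutions. Indeed, each Fourier coefficient is uniformly Lipschitz in time by (2.3), and $\int_0^\infty\|(1-P_R)u\|^2dt\le\|u_0\|^2/m(R)$. Hence a subsequence converges weakly at every time and strongly at almost every time. This suffices to pass to the limit in the equation and in (E).

## 3. Proof of Theorem 4

For the two lemmas below, fix any $\sigma\ge1$, any $0<\lambda<\bar N<\infty$, and a good time $t_0$. Define $N(t)$ for $t\ge t_0$ by
$$2\sigma\int_\lambda^{N(t)}\frac{dr}{r\,m(r)}=t-t_0$$
until $N$ reaches $\bar N$, and put $N=\bar N$ afterwards. Then $N$ is Lipschitz and $0\le\dot N\le Nm(N)/(2\sigma)$. Set
$$M(t,\xi)=\max\Big(1,\frac{\min(|\xi|,N(t))}{\lambda}\Big)^\sigma,\qquad\omega(t)=\Big(\frac{N(t)}\lambda\Big)^{2\sigma},\qquad\chi=\omega-M^2 .$$
Thus $M(t_0,\cdot)=1$, and $\chi(t,\xi)=0$ for $|\xi|\ge N(t)$. For each $\xi$ and almost every $t$,
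$$\partial_tM^2=\dot\omega\,1_{|\xi|>N}\le m(N)\,\omega\,1_{|\xi|>N}\le m(|\xi|)M^2. \tag{3.1}$$
Define
$$Y(t)=\int_\Gamma M^2|\hat u|^2,\qquad Z(t)=\int_\Gamma mM^2|\hat u|^2,\qquad\Pi(t)=2\langle Q(u),\chi(t,D)u\rangle .$$
The weight $M$ is bounded. Hence $Y$ is bounded, and $Z$ and $\Pi$ are locally integrable by (E) and (2.3).

**Lemma 6.** *For all $t\ge t_0$,*
$$Y(t)\le\|u(t_0)\|^2+\int_{t_0}^t\big(|\Pi|-Z\big)\,dt'. \tag{3.2}$$

*Proof.* Let $\mathcal E(t)=\|u(t)\|^2+2\int_{t_0}^t\mathcal D$. By (E), $\mathcal E(t)\le \mathcal E(t')$ for $t'=t_0$ and for almost every $t'\in(t_0,t)$. Since $\dot\omega\ge0$ and $\omega(t_0)=1$,
$$\omega(t)\mathcal E(t)=\mathcal E(t)+\int_{t_0}^t\dot\omega(t')\mathcal E(t)\,dt'\le \mathcal E(t_0)+\int_{t_0}^t\dot\omega(t')\mathcal E(t')\,dt'.$$
The product rule for $\omega(t)\int_{t_0}^t\mathcal D$ turns this into
$$\omega(t)\|u(t)\|^2\le\|u(t_0)\|^2+\int_{t_0}^t\!\int_\Gamma\big(\dot\omega|\hat u|^2-2\omega e\big). \tag{3.3}$$

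Next, $P_{\bar N}u$ is absolutely continuous with values in $L^2$. The multiplier $\chi$ is supported in $|\xi|\le\bar N$, is uniformly Lipschitz in $t$, and vanishes at $t_0$. The equation and the product rule therefore give the identity
$$\int_\Gamma\chi(t)|\hat u(t)|^2=\int_{t_0}^t\Big[\int_\Gamma\big(\partial_t\chi\,|\hat u|^2-2\chi e\big)+\Pi\Big]. \tag{3.4}$$
Subtracting (3.4) from (3.3), we get
$$Y(t)\le\|u(t_0)\|^2+\int_{t_0}^t\Big[\int_\Gamma\big(\partial_tM^2\,|\hat u|^2-2M^2e\big)-\Pi\Big].$$
Now use (3.1) and $e\ge m|\hat u|^2$. ∎

The constant in the next lemma does not depend on $N$.

**Lemma 7.** *For almost every $t\ge t_0$,*
$$|\Pi|\le c_\sigma A\Big(\int_{|\xi|<N}g\,|\hat u|\Big)Z, \tag{3.5}$$
$$|\Pi|\le c_\sigma A\Big(\int_{|\xi|<N}|\xi|^\beta|\hat u|\Big)\int_\Gamma hM^2|\hat u|^2. \tag{3.6}$$

*Proof.* Take $z_i=\hat u(t,\xi_i)$, and write $\chi_i,M_i$ for the values at $\xi_i$. By absolute convergence we may symmetrize:
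$$\Pi=\frac23\int_\Sigma S,\qquad S=\chi_1b_{123}+\chi_2b_{231}+\chi_3b_{312}.$$
By the first identity in (Q1), $S$ is invariant under all permutations of the indices. Hence
$$|\Pi|\le4\int_{\Sigma\cap\{r_1\le r_2\le r_3\}}|S| .$$
On this region $S=0$ unless $r_1<N$. The second identity in (Q1) gives
$$S=(M_3^2-M_1^2)\,b_{123}+(M_3^2-M_2^2)\,b_{231}.$$

We have $r_3-r_2\le r_1$ and $r_3\le2r_2$. As a function of $r=|\xi|$, the weight $M$ is nondecreasing and $Mr^{-\sigma}$ is nonincreasing. Therefore $M_3\le2^\sigma M_2$. Also, by Bernoulli's inequality,
$$0\le M_3^2-M_2^2\le M_3^2\big(1-(r_2/r_3)^{2\sigma}\big)\le2\sigma M_3^2\,\frac{r_1}{r_2}.$$
By (Q2),
$$|b_{123}|\le Ar_1^\beta h(r_2)|z_1||z_2||z_3|,\qquad|b_{231}|\le Ar_2r_1^{\beta-1}h(r_2)|z_1||z_2||z_3|.$$
Combining these bounds,
$$4|S|\le c_\sigma A\,1_{r_1<N}\,r_1^\beta\,h(r_2)\,M_2M_3\,|z_1||z_2||z_3|.$$
The monotonicity of $h/m$, $m$ and $h$ gives
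$$h(r_2)\le\frac{h(r_1)}{m(r_1)}\sqrt{m(r_2)m(r_3)},\qquad h(r_2)\le\sqrt{h(r_2)h(r_3)}.$$
With (2.2), these yield (3.5) and (3.6), respectively. ∎

**Proof of (2.5).** Take $\sigma=s$, $t_0=0$, and $\lambda$ as in (2.4). On $|\xi|<N$ we have $M=W_\lambda$. By Cauchy–Schwarz, $\int_{|\xi|<N}g|\hat u|\le\Theta(\lambda)\sqrt Y$. Put $q=c_sA\Theta(\lambda)$. Then (3.2) and (3.5) give
$$Y(t)\le\tilde Y(t):=\|u_0\|^2+\int_0^t\big(q\sqrt Y-1\big)Z\,dt' .$$
The function $\tilde Y$ is continuous, and $q\sqrt{\tilde Y(0)}<1$. As long as $q\sqrt{\tilde Y}<1$, the integrand is nonpositive, so $\tilde Y$ does not increase. Hence $q\sqrt{\tilde Y}$ never reaches $1$, and $Y(t)\le\|u_0\|^2$ for all $t$.

For $t\ge T$ we have $N(t)=\bar N$, whatever the value of $\bar N$. Let $\bar N\to\infty$. Monotone convergence gives (2.5).

**Proof of (2.6).** By (2.4) and (2.5), for $t\ge T$,
$$A\int_\Gamma|\xi|^\beta|\hat u(t)|\le B:=\frac{\big\||\xi|^\beta/W_\lambda\big\|}{c_s\Theta(\lambda)}<\infty .$$
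Since $h$ is nondecreasing and $h/m\to0$, there is $C'$ such that $c_\sigma Bh\le m+C'$ everywhere. By (O), choose $\lambda'$ with $2\sigma\int_{\lambda'}^\infty\frac{dr}{rm(r)}\le\tau/2$.

Given $t\ge T+\tau$, pick a good time $t_0\in[t-\tau,t-\tau/2]$. Apply the lemmas with parameters $\sigma,\lambda',t_0$. By (3.6), $|\Pi|\le Z+C'Y$. Thus (3.2) and Gronwall's inequality give $Y(t)\le e^{C'\tau}\|u_0\|^2$. Again $N(t)=\bar N$, and letting $\bar N\to\infty$ proves (2.6).

Finally, $\ell$ grows at most polynomially, and hence so does $h$. By (Q2) and (2.2), $L$ and the bilinear map associated with $Q$ are continuous on $\bigcap_\sigma H^\sigma$. Differentiating the equation repeatedly gives smoothness in time. ∎

## 4. Proofs of Theorems 1 and 3

We first verify (Q1) and (Q2). Below, $c$ denotes a complex normalizing constant, and $h=1$ unless stated otherwise.

**Case (a).** Here $Q(\theta)=\frac12(\theta^2)_x$ and $b_{123}=c\,\xi_1z_1z_2z_3$. Both conditions hold with $\beta=1$.

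**Case (d).** Write $\hat v=V(\xi)\hat\theta$, where $\xi\cdot V(\xi)=0$. Then $Q(\theta)=\operatorname{div}(\theta v)$ and
$$b_{123}=c\,\xi_1\cdot\big(V(\xi_2)+V(\xi_3)\big)z_1z_2z_3. \tag{4.1}$$
The cyclic sum is a multiple of $\sum_j\xi_j\cdot V(\xi_j)=0$. Since $V$ is bounded, (Q2) holds with $\beta=1$.

**Case (b).** Formula (4.1) with $V=i\xi^\perp|\xi|^{-2\gamma}$ becomes
$$b_{123}=c\,J\,(r_2^{-2\gamma}-r_3^{-2\gamma})z_1z_2z_3,\qquad J=\xi_1\cdot\xi_2^\perp=\xi_2\cdot\xi_3^\perp=\xi_3\cdot\xi_1^\perp .$$
When $\theta v$ is not locally integrable, this symmetrized expression is the standard commutator definition of the nonlinearity [2, 19]. Condition (Q1) holds as in case (d).

To check (Q2), assume by symmetry that $r_2\le r_3$. Use $|J|\le r_1r_2$ and, if $r_1\le r_2$, the mean value theorem. This gives
$$|J|\,(r_2^{-2\gamma}-r_3^{-2\gamma})\le\begin{cases}2r_1^2r_2^{-2\gamma},&r_1\le r_2,\\ r_1r_2^{1-2\gamma},&r_2\le r_1.\end{cases} \tag{4.2}$$
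Both expressions are at most $2r_1r_{\min}^{1-2\gamma}$. So (Q2) holds with $\beta=2-2\gamma$.

**Case (c).** Take $u=|D|^{-\gamma}\theta$ as the unknown. The symbol of case (b) is multiplied by
$$(r_2r_3/r_1)^\gamma=(r_1r_2r_3)^\gamma\,r_1^{-2\gamma}.$$
Condition (Q1) holds because the cyclic sum of $r_1^{-2\gamma}(r_2^{-2\gamma}-r_3^{-2\gamma})$ is zero.

In the first case of (4.2) we have $r_3\le2r_2$, and the bound becomes $4r_1^{2-\gamma}$. In the second we have $r_3\le2r_1$, and it becomes $2r_1r_2^{1-\gamma}$. So (Q2) holds with $\beta=2-\gamma$.

**Navier–Stokes.** Let $\mathbb P$ be the Leray projection, and put $Q(u)=-\mathbb P\operatorname{div}(\mathbb Pu\otimes\mathbb Pu)$. With $w_j=\mathbb P(\xi_j)z_j$,
$$b_{123}=c\big[(\xi_1\cdot w_2)(w_1\cdot w_3)+(\xi_1\cdot w_3)(w_1\cdot w_2)\big].$$
In the cyclic sum, the coefficient of $w_1\cdot w_3$ is $c(\xi_1+\xi_3)\cdot w_2=-c\,\xi_2\cdot w_2=0$. The other two coefficients vanish in the same way. Thus (Q1) holds, and (Q2) holds with $\beta=1$.

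**Hall–MHD.** The unknown is $u=(v,B)$, and $Lu=(-\nu_1\Delta v,-\nu_2\Delta B)$ with $\nu_1,\nu_2>0$. The nonlinearity is
$$Q(u)=\big(\mathbb P\operatorname{div}(B\otimes B-v\otimes v),\ \operatorname{curl}(v\times B)-\operatorname{curl}\operatorname{div}(B\otimes B)\big),$$
with $\mathbb P$ applied to the inputs as above. The usual energy cancellation $\langle Q(u),u\rangle=0$ for smooth fields gives (Q1) for the symmetrized symbol.

The symbol is bounded by $Cr_1(1+r_1)\le2Cr_1(1+r_{\rm med})$. So we take $\beta=1$, $h=1+r$ and $m=\min(\nu_1,\nu_2)r^2$. Then $h/m$ decreases to zero, and $g=C(1+|\xi|^{-1})$ is locally square integrable in dimension three. Theorem 4 now proves Theorem 3(2).

**The time bounds.** Let $h=1$ and $m=r^{2\alpha}$, with $0<2\alpha<\beta+d/2$. Then $g=|\xi|^{\beta-2\alpha}$ is locally square integrable, and
$$\Theta(\lambda)\le C\lambda^{\beta+d/2-2\alpha}.$$
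On $\mathbb R^d$ this follows by scaling. On $\mathbb T^d$, compare each term of the sum with the integral over the unit cube centered at that lattice point; the comparison is uniform in $\lambda$.

For $u_0\ne0$, condition (2.4) therefore holds when $\lambda$ is a small constant times $\|u_0\|^{-1/(\beta+d/2-2\alpha)}$. Then $T=(s/\alpha)\lambda^{-2\alpha}$. This proves Theorem 1(2) and Theorem 3(1).

For Theorem 1(1), we may replace $m$ by $\max(m,m(1))$, because $|\xi|\ge1$ on $\Gamma$. For $\lambda\le1$ we have $\Theta(\lambda)=\lambda^s\Theta(1)$. Choose $\lambda^{-s}=1+c_sA\Theta(1)\|u_0\|$. Then (2.4) holds, and
$$T=\frac2{m(1)}\log\big(1+c_sA\Theta(1)\|u_0\|\big)+2s\int_1^\infty\frac{dr}{r\,m(r)}.\qquad∎$$

**Remark 8.** In the scale $L=\log^p(2+|D|)$, the condition $p>1$ is also necessary in cases (b)–(d) on the torus. The nonlinearity vanishes on functions of $x_1$ alone. For $p\le1$, the linear solution with datum $\sum_{k\ge1}k^{-1}\sin kx_1$ has sine coefficients at least $k^{-1}(2+k)^{-t}$, so it is never $C^\infty$.

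## 5. Permanent shocks: proof of Theorem 2

We build an explicit subsolution for odd solutions. Odd profiles were used to prove shock formation in [1, 15, 9]. Here the subsolution must also survive for all time.

### 5.1. The operator

Since $K$ is nonincreasing, there is a positive measure $\mu$ on $(0,\pi]$ with $K(y)=\int_{[y,\pi]}\frac{d\mu(\rho)}{2\rho}$ for almost every $y$. By Fubini's theorem, $\int\rho^\kappa d\mu<\infty$ and
$$L=\int(I-\mathcal A_\rho)\,d\mu(\rho),\qquad\mathcal A_\rho w(x)=\frac1{2\rho}\int_{x-\rho}^{x+\rho}w .$$
Define
$$m_K(r)=\int\min(1,r^2\rho^2)\,d\mu(\rho).$$
This function is positive, continuous and nondecreasing, and $m_K(r)\le Cr^\kappa$. Since $1-\frac{\sin y}y\asymp\min(1,y^2)$, we have $\ell(k)\asymp m_K(|k|)$. Thus $\sum1/(k\ell(k))$ converges exactly when $m_K$ satisfies (O). Part 1 follows from Theorem 1.

From now on assume
$$\int_1^\infty\frac{dr}{r\,m_K(r)}=\infty. \tag{5.1}$$

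Let $w$ be smooth, odd and $2\pi$-periodic. Its primitive is even and periodic. So for $x,\rho\in(0,\pi]$,
$$\mathcal A_\rho w(x)=\frac1{2\rho}\int_{|x-\rho|}^{\min(x+\rho,\,2\pi-x-\rho)}w .$$
The integral is over a subinterval of $[0,\pi]$ of length at most $2\rho$. This has two consequences.

* **(P1)** If $w\ge0$ on $[0,\pi]$, then $\mathcal A_\rho w\ge0$ there.
* **(P2)** If $w|_{[0,\pi]}$ has a negative minimum at $x$, then $\mathcal A_\rho w(x)\ge w(x)$ for every $\rho$. Hence $Lw(x)\le0$.

### 5.2. The profile

Fix $\nu\in(\kappa,1)$. For $0<\delta\le2$, put
$$z=\sin\frac x2,\qquad R=\sqrt{z^2+\delta^2},\qquad f=z\,(R^{-1}+R^{-\nu}),\qquad p=\partial_zf,$$
$$\Psi(x,\delta)=f\cos\frac x2=\frac12(R^{-1}+R^{-\nu})\sin x .$$
The function $\Psi$ is smooth, odd and $2\pi$-periodic in $x$, and positive on $(0,\pi)$.

**Lemma 9.** *For $0<x<\pi$ and $0<\delta\le2$, with $C_1$ depending only on $\nu$,*
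$$p\ge(1-\nu)R^{-\nu},\qquad\Psi_x\ge\frac p2-2,\qquad-\frac{\Psi_{xx}}\Psi\le\frac p\delta+1, \tag{5.2}$$
$$\delta^{1/2}\frac{|\partial_\delta\Psi|}\Psi\le\frac p{1-\nu}, \tag{5.3}$$
$$L\Psi\le C_1m_K(1/R)\,\Psi. \tag{5.4}$$

*Proof.* For $j\in\{\nu,1\}$, the $z$-derivatives of $f_j=zR^{-j}$ are
$$f_j'=R^{-j-2}\big(\delta^2+(1-j)z^2\big),\qquad f_j''=-jzR^{-j-4}\big(3\delta^2+(1-j)z^2\big).$$
Consequently, for $0<z<1$,
$$p\ge(1-\nu)(\delta^2R^{-3}+R^{-\nu}),\qquad zp\le f,\qquad\frac zR\le f\le2,\qquad|f''|\le\frac{3zp}{R^2}\le\frac{3fp}\delta .$$
Differentiating $\Psi$ gives
$$\Psi_x=\tfrac12(1-z^2)p-\tfrac12zf,\qquad\Psi_{xx}=\tfrac14\cos\tfrac x2\,\big((1-z^2)f''-3zp-f\big).$$
These formulas prove (5.2).

Next, $|\partial_\delta\Psi|\le\delta R^{-2}\Psi$. By the arithmetic–geometric mean inequality, together with $R\ge\delta$ and $\delta\le2$,
$$\frac p{1-\nu}\ge2\delta R^{-2}R^{(1-\nu)/2}\ge\delta^{3/2}R^{-2}.$$
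This proves (5.3).

For (5.4), fix $x$ and write $R=R(x)$. It suffices to prove
$$(I-\mathcal A_\rho)\Psi(x)\le C_1\min(1,\rho^2/R^2)\,\Psi(x). \tag{5.5}$$
For $\rho\ge R/2$ this follows from (P1). Suppose that $\rho<R/2$.

The functions $f_j$ are homogeneous of degree $1-j\ge0$ in $(z,\delta)$, and $R\le3$. Hence $|\partial_x^k\Psi(y)|\le CR(y)^{-k}$ for $k=2,3$ and all $y$. Since $R(\cdot)$ is $\frac12$-Lipschitz, $|\partial_x^k\Psi|\le CR^{-k}$ on $[x-R,x+R]$.

Let $x_*\in\{0,\pi\}$ be the endpoint nearest to $x$, and put $d_x=|x-x_*|$. We claim that
$$|\Psi_{xx}(x+y)+\Psi_{xx}(x-y)|\le Cd_xR^{-3}\qquad(0\le y\le R/2).$$
If $d_x\ge R/2$, use the bound with $k=2$. Otherwise, note that the left side vanishes when $x$ is replaced by $x_*$, because $\Psi$ is odd about $x_*$. The bound with $k=3$ then proves the claim.

Taylor's formula now gives $|(I-\mathcal A_\rho)\Psi(x)|\le C\rho^2d_xR^{-3}$. Since $\Psi(x)\ge\frac{\sin x}{2R}\ge\frac{d_x}{\pi R}$, we obtain (5.5). ∎

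### 5.3. The amplitude and the width

Since $m_K(r)\le Cr^\kappa$ and $\nu>\kappa$, there is $C_2$ such that
$$C_1m_K(r)\le\frac{1-\nu}4\,a\,r^\nu\qquad\text{whenever }r\ge r_*(a):=(C_2/a)^{1/(\nu-\kappa)}.$$
By the monotonicity of $m_K$, it follows that
$$C_1m_K(r)-\frac{1-\nu}4\,a\,r^\nu\le C_1m_K(r_*(a))\qquad\text{for all }a,r>0. \tag{5.6}$$

Put $F(a)=2a+1+C_1m_K(r_*(a))$, and define $a(t)$ by
$$\int_{a(t)}^{a_0}\frac{da}{aF(a)}=t,\qquad\text{so that}\qquad\dot a=-aF(a).$$
For $a\le1$ we have $F(a)\le Cm_K(r_*(a))$. The substitution $r=r_*(a)$ and (5.1) then give $\int_0^1\frac{da}{aF(a)}=\infty$. Hence $a(t)$ is defined and positive for all $t\ge0$, and it decreases to zero. This is the only use of (5.1).

For $a\ge1$ we have $F(a)\le2a+C$. Therefore
$$\int_0^\infty a(t)\,dt=\int_0^{a_0}\frac{da}{F(a)}\longrightarrow\infty\qquad\text{as }a_0\to\infty .$$
Let $c_0=(1-\nu)/16$. For all sufficiently large $a_0$, there is thus $t_1<\infty$ with $c_0\int_0^{t_1}a=1$. For $0<\eta<1$, define
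$$\delta(t)=\Big(1-c_0\int_0^ta\Big)_+^2+\eta,\qquad\phi(x,t)=a(t)\Psi(x,\delta(t)).$$
Then $\delta$ is $C^1$, with $\eta\le\delta\le2$ and $|\dot\delta|\le2c_0a\,\delta^{1/2}$. Also $\delta=\eta$ for $t\ge t_1$. At $t=0$ we have $R\ge1$, so $\phi(x,0)\le a_0\sin x$ on $[0,\pi]$.

### 5.4. Comparison

Fix $t_2\ge t_1$, and let $0<\epsilon\le\min(1,\eta\,a(t_2)/8)$. On $(0,\pi)\times[0,t_2]$, Lemma 9 and (5.6) give
$$\begin{aligned}\frac{\phi_t-\phi\phi_x+L\phi-\epsilon\phi_{xx}}\phi&\le\frac{\dot a}a+\frac{ap}8-\Big(\frac{ap}2-2a\Big)+C_1m_K(1/R)+\Big(\frac{ap}8+1\Big)\\&\le-F(a)+2a+1+C_1m_K(1/R)-\frac{1-\nu}4\,aR^{-\nu}\\&\le0 .\end{aligned}$$

Let $\theta^\epsilon$ be the global smooth solution of
$$\theta_t=\theta\theta_x-L\theta+\epsilon\theta_{xx},\qquad\theta(x,0)=a_0\sin x.$$
It is odd, by uniqueness. Choose $\Lambda>\sup_{t\le t_2}\|\phi_x\|_{L^\infty}$, and put $w=e^{-\Lambda t}(\theta^\epsilon-\phi)$. Then $w$ is odd, vanishes at $x=0$ and $x=\pi$, and is nonnegative on $[0,\pi]$ at $t=0$. On $(0,\pi)\times(0,t_2]$ it satisfies
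$$w_t+(\Lambda-\phi_x)w-\theta^\epsilon w_x+Lw-\epsilon w_{xx}\ge0 .$$
At a negative minimum of $w$ over $[0,\pi]\times[0,t_2]$, we would have $w_t\le0$, $w_x=0$ and $w_{xx}\ge0$. By (P2), we would also have $Lw\le0$. The left side would then be strictly negative, a contradiction. Hence $\theta^\epsilon\ge\phi$ on $[0,\pi]\times[0,t_2]$.

The standard maximum principle and $L^1$ contraction bound $\theta^\epsilon$ uniformly in $L^\infty\cap BV$. So subsequences converge in $C_{\rm loc}([0,\infty);L^2)$ as $\epsilon\to0$, and the limits are Leray–Hopf solutions. Any such limit $\theta$ is odd and satisfies
$$\theta(x,t_2)\ge a(t_2)\Psi(x,\eta)\ge a(t_2)\frac{z}{\sqrt{z^2+\eta^2}}\cos\frac x2\qquad\text{for a.e. }x\in(0,\pi).$$
Let $\eta\to0$. Since $t_2\ge t_1$ was arbitrary, Theorem 2 follows. ∎

**Remark 10.** Theorem 1(1) fails in case (a) for *every* $m$ that violates (O) and satisfies $m(r)=O(r^{\kappa_0})$ at infinity for some $\kappa_0\in(0,1)$. To see this, define $\mu$ on $(0,1]$ by $\mu([1/r,1])=m(r)$ for $r\ge1$. Then $\int\rho^\kappa d\mu<\infty$ for $\kappa>\kappa_0$, and
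$$m(r)\le m_K(r)\le m(r^2)+\int\rho\,d\mu\qquad(r\ge1).$$
So (5.1) holds. A constant multiple of the corresponding operator (1.2) has symbol at least $m(|k|)$ for $k\neq0$, and Theorem 2(2) applies to it.
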